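\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Mid}{\mathrm{Mid}}

\begin{document}

\title{The asymptotic coarse Lipschitz structure of $\ell_p$ and $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
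We determine which of the spaces $\ell_p$, $1\le p<\infty$, and $c_0$ are characterized up to isomorphism by their asymptotic coarse Lipschitz structure. They are exactly the spaces $\ell_p$ with $1<p<\infty$. At both endpoints, rigidity fails already for uniform homeomorphisms. We construct a Banach space which is uniformly homeomorphic to $\ell_1$ and embeds linearly into no separable dual, and a Banach space which is uniformly homeomorphic to $c_0$ and does not embed linearly into $c_0$.
\end{abstract}

\maketitle

\section{Introduction}

How much of the metric of a Banach space can be forgotten before its linear structure is lost? For the classical sequence spaces, the reference result is due to W. B. Johnson, J. Lindenstrauss and G. Schechtman \cite{JLS}: if $1<p<\infty$, a Banach space uniformly homeomorphic to $\ell_p$ is isomorphic to $\ell_p$. The same holds for coarse Lipschitz equivalences, which ignore errors of bounded size (see \cite[Theorem 8.6.1]{BaL}). B. M. Braga and G. Lancien \cite{BrL} proposed to ignore much larger errors, namely all those which grow sublinearly.

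Let us recall their definition. All Banach spaces in this paper are real. A map $f:X\to Y$ between Banach spaces is \emph{coarse Lipschitz} if there is $L\ge1$ such that $\|f(x)-f(x')\|\le L\|x-x'\|+L$ for all $x,x'\in X$. The spaces $X$ and $Y$ are \emph{asymptotically coarse Lipschitz equivalent} if there are coarse Lipschitz maps $f:X\to Y$ and $g:Y\to X$ with
\[\lim_{\|x\|\to\infty}\frac{\|g(f(x))-x\|}{\|x\|}=0\quad\text{and}\quad\lim_{\|y\|\to\infty}\frac{\|f(g(y))-y\|}{\|y\|}=0.\]
If both numerators are bounded, they are \emph{coarse Lipschitz equivalent}. This is the case, in particular, for uniformly homeomorphic spaces. A close relative of the asymptotic notion, sublinear bilipschitz equivalence, was studied for groups by Y. Cornulier \cite{Co}.

Braga and Lancien proved that a Banach space asymptotically coarse Lipschitz equivalent to $\ell_p$, for $p\in[2,\infty)$, is isomorphic to $\ell_p$ \cite[Theorem 1]{BrL}. They left open the range $p\in[1,2)$ \cite[Remark 4.7]{BrL}. Our main result settles the whole scale, with both of its endpoints.

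\begin{theoremi}\label{ThmMain}
Let $Y$ be either $c_0$ or $\ell_p$ for some $p\in[1,\infty)$. The following are equivalent.
\begin{enumerate}
\item Every Banach space asymptotically coarse Lipschitz equivalent to $Y$ is isomorphic to $Y$.
\item Every Banach space uniformly homeomorphic to $Y$ is isomorphic to $Y$.
\item $Y=\ell_p$ with $1<p<\infty$.
\end{enumerate}
\end{theoremi}

The implication (3)$\Rightarrow$(1) is proved in Section \ref{SecLp}. In fact, we obtain it for all finite sums $\ell_{p_1}\oplus\dots\oplus\ell_{p_n}$ with exponents in $(1,\infty)\setminus\{2\}$ (Theorem \ref{ThmSums}). This was known when all exponents exceed $2$ \cite[Theorem 4.5]{BrL}, and for uniform homeomorphisms by the work of N. Kalton and L. Randrianarivony \cite[Theorem 5.3]{KR}.

Most of the novelty lies in the implication (2)$\Rightarrow$(3), which consists of two counterexamples.

\begin{theoremi}[Proved in Section \ref{SecL1}]\label{ThmL1}
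There is a Banach space $X_1$ which is uniformly homeomorphic to $\ell_1$ and is not isomorphic to a subspace of any separable dual space.
\end{theoremi}

\begin{theoremi}[Proved in Section \ref{SecC0}]\label{ThmC0}
There is a Banach space $X_0$ which is not isomorphic to a subspace of $c_0$ and admits a Lipschitz bijection onto $c_0$ with uniformly continuous inverse.
\end{theoremi}

Whether $\ell_1$ and $c_0$ are determined by their uniform structure has been asked since the work \cite{JLS}; see \cite{Li} and \cite[Table 1]{GLZ}. To our knowledge, both questions were still open, even for coarse Lipschitz equivalences (for $c_0$, see \cite[Remark 8.6.3]{BaL}). The examples of nonisomorphic uniformly homeomorphic spaces in \cite{Ri,K1,K2}, and the recent separable Lipschitz equivalent pair of \cite{OAI}, concern other spaces. On the positive side, G. Godefroy, N. Kalton and G. Lancien showed that a space Lipschitz equivalent to $c_0$ is isomorphic to $c_0$ \cite{GKL1}, and that a space uniformly homeomorphic to $c_0$ has summable Szlenk index and dual isomorphic to $\ell_1$ \cite{GKL2}. By Theorem \ref{ThmC0}, the first of these results breaks down if only one of the two maps is required to be Lipschitz and the other is uniformly continuous.

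We close the introduction with a consequence for asymptotic smoothness. By \cite[Theorem 2]{BrL}, if $p\in(1,\infty]$ and $X$ is $p$-asymptotically uniformly smooth, then every space asymptotically coarse Lipschitz equivalent to $X$ has a $p'$-asymptotically uniformly smooth renorming for each $p'<p$. For finite $p$, Kalton's examples \cite{K2} show that one cannot take $p'=p$. The case $p=\infty$ is that of \emph{asymptotically uniformly flat} norms, such as the norm of $c_0$. A separable space with such a norm embeds linearly into $c_0$ (\cite{GKL1}; see also \cite{BaL}). So Theorem \ref{ThmC0} shows that the loss is unavoidable for $p=\infty$ as well.

\begin{corollaryi}
The class of Banach spaces with an equivalent asymptotically uniformly flat norm is not stable under uniform homeomorphisms.
\end{corollaryi}

\section{Preliminaries}

This section contains the two properties of asymptotic coarse Lipschitz equivalences needed in Section \ref{SecLp}. Sections \ref{SecL1} and \ref{SecC0} do not depend on it, nor on each other. We write $B_X$ for the closed unit ball of $X$.

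\subsection{A uniform lower estimate}
We call $f:X\to Y$ a \emph{sublinear embedding} if there are $L\ge1$ and a function $\eps$ with $\lim_{R\to\infty}\eps(R)=0$ such that
\begin{equation}\label{EqSub}
\frac1L\|x-x'\|-\eps(R)R\le\|f(x)-f(x')\|\le L\|x-x'\|+L
\end{equation}
for all $R>0$ and all $x,x'\in RB_X$. This property is preserved by composition, on either side, with linear isomorphic embeddings.

\begin{proposition}\label{PropSub}
If $f:X\to Y$ and $g:Y\to X$ witness an asymptotic coarse Lipschitz equivalence, then both are sublinear embeddings.
\end{proposition}

\begin{proof}
Let $L$ be a coarse Lipschitz constant for both maps. The quantity $\eta(R)=\sup_{x\in RB_X}\|g(f(x))-x\|$ is finite and $\eta(R)/R\to0$. For $x,x'\in RB_X$,
\[\|x-x'\|\le2\eta(R)+L\|f(x)-f(x')\|+L.\]
This gives \eqref{EqSub} for $f$, and the case of $g$ is symmetric.
\end{proof}

\begin{remark}
In \cite[Proposition 2.3]{BrL}, a lower estimate is given for pairs with $\|x-x'\|>\theta\max\{\|x\|,\|x'\|\}$, with a multiplicative constant depending on $\theta$. As explained in \cite[Remark 4.4]{BrL}, that is too weak for a midpoint argument. What matters in \eqref{EqSub} is that $L$ does not depend on $\theta$.
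\end{remark}

\subsection{Ultrapowers}
The next statement is implicit in \cite[Section 4]{BrL}. We use the theorem of S. Heinrich and P. Mankiewicz \cite{HM} that a separable Banach space which is Lipschitz equivalent to a reflexive space $W$ is isomorphic to a complemented subspace of $W$.

\begin{proposition}\label{PropCompl}
Let $p_1,\dots,p_n\in(1,\infty)$. If $X$ is asymptotically coarse Lipschitz equivalent to $Y=\bigoplus_i\ell_{p_i}$, then $X$ is isomorphic to a complemented subspace of $\bigoplus_iL_{p_i}[0,1]$.
\end{proposition}

\begin{proof}
Let $f$ and $g$ witness the equivalence. Each $x\in X$ is the limit of $g(y_k)/k$ whenever $\|y_k-f(kx)\|\le1$. Taking the $y_k$ in a countable dense set shows that $X$ is separable.

Fix a nonprincipal ultrafilter $\cU$ on $\N$. By \cite[Proposition 3.4]{BrL}, there is a Lipschitz equivalence $F$ from the ultrapower $X_\cU$ onto $Y_\cU$, which is of the form $\bigoplus_iL_{p_i}(\mu_i)$. A back-and-forth argument gives a separable closed subspace $Z$ with $X\subset Z\subset X_\cU$, and separable closed sublattices $W_i\subset L_{p_i}(\mu_i)$, such that $F(Z)=\bigoplus_iW_i$. So $Z$ is isomorphic to a complemented subspace of $\bigoplus_iW_i$, and hence of $\bigoplus_iL_{p_i}[0,1]$. In particular $X$ is reflexive, and the weak limit along $\cU$ is a projection of $Z$ onto $X$.
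\end{proof}

\section{Asymptotic coarse Lipschitz structure of $\ell_p$, $p\in(1,\infty)$}\label{SecLp}

We follow the scheme of \cite{KR}, which combines approximate midpoints with Hamming graphs. The additional point is to find the midpoints on segments whose length is comparable to their distance from the origin.

\subsection{Approximate midpoints}
For $\delta>0$, let
\[\Mid(x,x',\delta)=\Big\{z:\max\{\|z-x\|,\|z-x'\|\}\le(1+\delta)\tfrac{\|x-x'\|}2\Big\}.\]

\begin{lemma}\label{LemMid}
Let $f:Z\to Y$ be coarse Lipschitz with $\limsup_{\|x\|\to\infty}\|f(x)\|/\|x\|>0$, and let $\delta\in(0,1)$. There are $\theta>0$, numbers $R_j\to\infty$, and points $x_j,x_j'\in R_jB_Z$ such that $\|x_j-x_j'\|\ge\theta R_j$ and
\[f(\Mid(x_j,x_j',\delta))\subset\Mid(f(x_j),f(x_j'),2\delta)\quad\text{for all }j.\]
\end{lemma}

\begin{proof}
For $\theta\in(0,1]$, put
\[\Lambda(\theta)=\limsup_{R\to\infty}\ \sup\Big\{\frac{\|f(x)-f(x')\|}{\|x-x'\|}:x,x'\in RB_Z,\ \|x-x'\|\ge\theta R\Big\},\]
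and let $\Lambda=\sup_\theta\Lambda(\theta)$. The hypotheses give $0<\Lambda<\infty$. Fix $\eta>0$ with $(1+\delta)(\Lambda+\eta)\le(1+2\delta)(\Lambda-\eta)$, and then $\theta$ with $\Lambda(\theta)>\Lambda-\eta$. Choose $R_j\to\infty$ and $x_j,x_j'\in R_jB_Z$ with $\|x_j-x_j'\|\ge\theta R_j$ and $\|f(x_j)-f(x_j')\|\ge(\Lambda-\eta)\|x_j-x_j'\|$.

Every $z\in\Mid(x_j,x_j',\delta)$ lies in $3R_jB_Z$, at distance at least $(1-\delta)\theta R_j/2$ from $x_j$ and from $x_j'$. As $\Lambda((1-\delta)\theta/6)\le\Lambda$, for all large $j$ and all such $z$ we get
\[\|f(z)-f(x_j)\|\le(\Lambda+\eta)(1+\delta)\frac{\|x_j-x_j'\|}2\le(1+2\delta)\frac{\|f(x_j)-f(x_j')\|}2,\]
and likewise for $x_j'$. It remains to discard finitely many indices.
\end{proof}

Let $[\M]^k$ denote the set of increasing $k$-tuples from an infinite set $\M\subset\N$, with the Hamming distance $|\{i:n_i\ne m_i\}|$. We need the following case of \cite[Theorem 4.2]{KR}.

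\begin{lemma}\label{LemKR}
Let $q\in(1,\infty)$ and let $W$ be a finite sum of spaces $\ell_p$ with $q\le p<\infty$. There is $C>0$ such that, for every $k$ and every Lipschitz map $h:[\N]^k\to W$, some infinite $\M\subset\N$ satisfies $\mathrm{diam}\,h([\M]^k)\le C\,\Lip(h)k^{1/q}$.
\end{lemma}

\begin{theorem}\label{ThmNoEmb}
Let $r,p_1,\dots,p_n\in(1,\infty)$ with $r\notin\{p_1,\dots,p_n\}$. There is no sublinear embedding of $\ell_r$ into $\bigoplus_i\ell_{p_i}$.
\end{theorem}

\begin{proof}
Choose $1\le s<r<q$ so that no $p_i$ lies in $(s,q)$. Let $Y_1$ be the $\ell_s$-sum of $\R$ and the spaces $\ell_{p_i}$ with $p_i\le s$. Let $Y_2$ be the sum of the remaining $\ell_{p_i}$. If a sublinear embedding exists, we append to it the first coordinate functional of $\ell_r$. This gives a map $f=(f_1,f_2):\ell_r\to Y_1\oplus_1Y_2$ satisfying \eqref{EqSub}, and such that Lemma \ref{LemMid} applies to $f_1$. Fix $\delta\in(0,1)$ and $k\in\N$.

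We first describe the midpoints in $Y_1$. Disjointly supported vectors $a,b\in Y_1$ satisfy $\|a+b\|^s\ge\|a\|^s+\|b\|^s$. Given $w\in Y_1$, take a finite rank coordinate projection $P$ with $\|w-Pw\|\le\delta\|w\|$. Let $z\in\Mid(w,-w,2\delta)$. Then $\|z\pm Pw\|\le(1+3\delta)\|w\|$ for both signs, while $\|Pz\pm Pw\|\ge(1-\delta)\|w\|$ for at least one sign. Hence
\[\|z-Pz\|^s\le\big((1+3\delta)^s-(1-\delta)^s\big)\|w\|^s\le s4^s\delta\|w\|^s.\]
By translation, for all $y,y'\in Y_1$ there is a compact set $K$ with
\begin{equation}\label{EqMidY}
\Mid(y,y',2\delta)\subset K+4\delta^{1/s}\|y-y'\|B_{Y_1}.
\end{equation}

Let $\theta,R_j,x_j,x_j'$ be given by Lemma \ref{LemMid} for $f_1$. Fix a large $j$, and put $u=(x_j+x_j')/2$ and $t=\|x_j-x_j'\|/2$. Thus $\theta R_j/2\le t\le R_j$. Since $(1+\delta)^{1/r}<1+\delta$, for $N$ large enough all the points
\[\varphi(\bar n)=u+\delta^{1/r}k^{-1/r}t\sum_{i=1}^ke_{N+n_i},\qquad\bar n\in[\N]^k,\]
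belong to $\Mid(x_j,x_j',\delta)$. They also belong to $2R_jB_{\ell_r}$. As $t$ is large, we have $\Lip(f_2\circ\varphi)\le3L\delta^{1/r}k^{-1/r}t$ and $\|f_1(x_j)-f_1(x_j')\|\le4Lt$.

Apply Lemma \ref{LemKR} to $f_2\circ\varphi$, and take infinitely many pairwise disjoint tuples in the resulting set $[\M]^k$. By \eqref{EqMidY}, two of them, say $\bar n$ and $\bar m$, satisfy $\|f_1(\varphi(\bar n))-f_1(\varphi(\bar m))\|\le33L\delta^{1/s}t$. On the other hand, $\|\varphi(\bar n)-\varphi(\bar m)\|\ge\delta^{1/r}t$. So \eqref{EqSub} yields
\[\frac{\delta^{1/r}t}L-2R_j\eps(2R_j)\le33L\delta^{1/s}t+3CL\delta^{1/r}k^{1/q-1/r}t.\]
Divide by $\delta^{1/r}t$ and let $j\to\infty$. Since $R_j/t\le2/\theta$, we obtain
\[\frac1L\le33L\delta^{1/s-1/r}+3CLk^{1/q-1/r}.\]
The constants $L$ and $C$ do not depend on $\delta$ or $k$, so this is false for small $\delta$ and large $k$.
\end{proof}

\subsection{From embeddings to isomorphisms}
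The linear part of the argument is of the same kind as in \cite{JLS,KR}; we give the details. It rests on Johnson's theorem \cite{Jo}: for $2<p<\infty$, an operator into $L_p=L_p[0,1]$ which is compact as an operator into $L_2$ factors through $\ell_p$.

\begin{lemma}\label{LemLinear}
Let $p_1,\dots,p_n\in(1,\infty)\setminus\{2\}$, and let $X$ be a complemented subspace of $\bigoplus_iL_{p_i}$ containing no copy of $\ell_2$. Then $X$ is isomorphic to a complemented subspace of $Y=\bigoplus_i\ell_{p_i}$.
\end{lemma}

\begin{proof}
For $2<p<\infty$, the identity of $\ell_2$ factors through every noncompact operator $S:L_p\to L_2$. Indeed, there is a normalized weakly null sequence $(f_k)$ with $\inf_k\|Sf_k\|>0$. After passing to a subsequence, $(Sf_k)$ is equivalent to the unit vector basis of $\ell_2$, and $(f_k)$ is unconditional, hence dominated by that basis because $L_p$ has type $2$. Finally, the closed span of $(Sf_k)$ is complemented in $L_2$.

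The identity of $\ell_2$ factors neither through $X$ nor, by reflexivity, through $X^*$. By Johnson's theorem, for $p,q\in(2,\infty)$, every operator $L_p\to L_q$ which factors through $X$ or $X^*$ therefore factors through $\ell_q$.

Write $\Id_X=\sum_iB_iA_i$ with $A_i:X\to L_{p_i}$ and $B_i:L_{p_i}\to X$. By the above, $A_iB_j$ factors through $Y$ if $p_i,p_j>2$. Passing to adjoints, the same holds if $p_i,p_j<2$. Let $U=\sum_{p_i>2}B_iA_i$ and $V=\Id_X-U$. Since $Y$ is isomorphic to its square, $U^2$ and $V^2$ factor through $Y$. As $U$ and $V$ commute, so does
\[\Id_X=(U+V)^3=U^2(U+3V)+V^2(3U+V).\qedhere\]
\end{proof}

\begin{theorem}\label{ThmSums}
Let $1<p_1<\dots<p_n<\infty$, with $p_i\ne2$ for all $i$. Every Banach space $X$ asymptotically coarse Lipschitz equivalent to $\bigoplus_i\ell_{p_i}$ is isomorphic to $\bigoplus_i\ell_{p_i}$.
\end{theorem}

\begin{proof}
By Proposition \ref{PropSub} and Theorem \ref{ThmNoEmb}, $X$ contains no copy of $\ell_2$. By Proposition \ref{PropCompl} and Lemma \ref{LemLinear}, $X$ is isomorphic to a complemented subspace of $\bigoplus_i\ell_{p_i}$. Such a subspace is isomorphic to a sum $\bigoplus_iE_i$ with $E_i$ complemented in $\ell_{p_i}$ \cite{EW}, and each $E_i$ is either finite dimensional or isomorphic to $\ell_{p_i}$ \cite{Pe}.

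Suppose some $E_i$ is finite dimensional. Then $X$ embeds linearly into a finite sum of spaces $\ell_q$ with $q\in(1,\infty)\setminus\{p_i\}$. But Proposition \ref{PropSub} gives a sublinear embedding of $\ell_{p_i}$ into $X$. This contradicts Theorem \ref{ThmNoEmb}.
\end{proof}

Together with the case $p=2$, which is \cite[Corollary 3.6]{BrL}, this proves (3)$\Rightarrow$(1) in Theorem \ref{ThmMain}.

\begin{remark}
Theorem \ref{ThmSums} does not cover $\ell_p\oplus\ell_2$ for $p\neq2$. As far as we know, that case is open even for uniform homeomorphisms (see \cite[Section 3]{GLZ}).
\end{remark}

\section{A space uniformly homeomorphic to $\ell_1$}\label{SecL1}

We consider a convolution operator $T$ on $L_1$ which lifts to $\ell_1$ by a uniformly continuous map, although none of its powers lifts linearly. The space $X_1$ is the pullback of a quotient map $\ell_1\to L_1$ along $\Id-T$. It is modeled on the $\mathcal L_1$-spaces of Johnson and Lindenstrauss \cite{JL} and J. Bourgain \cite{Bo}. The use of nonlinear liftings to produce homeomorphisms goes back to I. Aharoni and Lindenstrauss \cite{AL}, and was developed in \cite{K1}. A triangular change of variables similar to the one in Proposition \ref{PropL1Homeo} appears in \cite{OAI}. The new ingredient here is Lemma \ref{LemLift}.

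\subsection{The lifting}
Let $\Omega=\{-1,1\}^\N$ with its Haar probability $m$. In this section $L_1=L_1(\Omega,m)$, and $\E_n$ is the conditional expectation on the first $n$ coordinates. Put $a_k=1/\ln(k+2)\in(0,1)$, let $\mu$ be the product probability on $\Omega$ whose $k$-th coordinate has mean $a_k$, and let
\[Tf=\mu*f,\qquad f\in L_1.\]
Then $\|T\|\le1$, and $T$ multiplies the Walsh function $\prod_{k\in S}\omega_k$ by $\prod_{k\in S}a_k$. Hence $T$ commutes with each $\E_n$, and $\|(\Id-\E_n)Tg\|_2\le a_{n+1}\|g\|_2$. As $a_n\to0$, we can choose $n_1<n_2<\cdots$ such that the projections $P_i=\E_{n_i}$ satisfy
\begin{equation}\label{EqDP}
\|(\Id-P_i)Tg\|_1\le2^{-i}\quad\text{whenever }\|g\|_\infty\le i.
\end{equation}
Let $E_i=P_i(L_1)$ and $E=(\bigoplus_{i\ge1}E_i)_{\ell_1}$, so that $E$ is isometric to $\ell_1$. Define $Q:E\to L_1$ by $Q((d_i)_i)=\sum_id_i$.

\begin{lemma}\label{LemLift}
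There is a map $s:L_1\to E$ such that $Q\circ s=T$ and
\[\|s(f)-s(g)\|\le\|f-g\|_1+5\|f-g\|_1^{1/2}\quad\text{for all }f,g\in L_1.\]
\end{lemma}

\begin{proof}
For $i\ge0$, let $\kappa_i(f)=\max\{-i,\min\{f,i\}\}$, and let $\tau_i=\kappa_i-\kappa_{i-1}$ for $i\ge1$. On the real line, the functions $\tau_i$ are nondecreasing and add up to the identity. Therefore
\begin{equation}\label{EqSlices}
\sum_{i\ge1}\|\tau_i(f)-\tau_i(g)\|_1=\|f-g\|_1.
\end{equation}
With $P_0=0$, define
\[s_i(f)=P_iT\kappa_i(f)-P_{i-1}T\kappa_{i-1}(f)\in E_i,\qquad i\ge1.\]
Then $s_i(f)=P_iT\tau_i(f)+v_{i-1}(f)$, where $v_i(f)=P_{i+1}(\Id-P_i)T\kappa_i(f)$. We have $v_0=0$. For $i\ge1$, the map $v_i$ is $2$-Lipschitz, and it is bounded by $2^{-i}$ because of \eqref{EqDP}. With $t=\|f-g\|_1$, \eqref{EqSlices} gives
\[\sum_{i\ge1}\|s_i(f)-s_i(g)\|_1\le t+2\sum_{i\ge1}\min\{t,2^{-i}\}\le t+2\sum_{i\ge1}\sqrt{t2^{-i}}\le t+5\sqrt t.\]
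Taking $g=0$ shows that $s(f)=(s_i(f))_i$ belongs to $E$. Finally, the sum defining $Qs(f)$ telescopes, so $Qs(f)=\lim_iP_iT\kappa_i(f)=Tf$.
\end{proof}

\subsection{The space $X_1$}
Let
\[X_1=\{(f,d)\in L_1\oplus_1E:Qd=f-Tf\}.\]
This is a closed subspace of $L_1\oplus_1E$. Theorem \ref{ThmL1} follows from the next two propositions.

\begin{proposition}\label{PropL1Homeo}
The space $X_1$ is uniformly homeomorphic to $\ell_1$.
\end{proposition}

\begin{proof}
Define $\Phi:X_1\to E$ and $\Psi:E\to X_1$ by
\[\Phi(f,d)=d+s(f)\quad\text{and}\quad\Psi(y)=(Qy,\,y-s(Qy)).\]
The map $\Psi$ takes values in $X_1$, since $Q(y-s(Qy))=Qy-TQy$. Clearly $\Phi\circ\Psi=\Id_E$. For $(f,d)\in X_1$ we have $Q\Phi(f,d)=(f-Tf)+Tf=f$, and so $\Psi(\Phi(f,d))=(f,d)$. By Lemma \ref{LemLift}, both maps have modulus of continuity at most $3t+5\sqrt t$.
\end{proof}

\begin{proposition}
The space $X_1$ does not embed linearly into a separable dual.
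\end{proposition}

\begin{proof}
Suppose that $Z^*$ is separable and that $J:X_1\to Z^*$ is linear with $\|x\|\le\|Jx\|\le C\|x\|$. Let $\iota_i:E_i\to E$ be the $i$-th inclusion. For $f\in E_i$, the vector $x_i(f)=(f,\iota_i(f-Tf))$ belongs to $X_1$, and $\|f\|_1\le\|x_i(f)\|\le3\|f\|_1$. Fix a nonprincipal ultrafilter $\cU$, and put
\[Sf=w^*\text{-}\lim_{i,\cU}Jx_i(f)\quad\text{for }f\in\bigcup_iE_i.\]
This extends to a bounded operator $S:L_1\to Z^*$. If $f\in E_k$ and $i\ge k$, then $\|x_i(f)-x_k(f)\|\le2\|f-Tf\|_1$. By weak$^*$ lower semicontinuity of the norm, $\|Sf-Jx_k(f)\|\le2C\|f-Tf\|_1$. By density, it follows that
\[\|f\|_1\le\|Sf\|+2C\|f-Tf\|_1\quad\text{for all }f\in L_1.\]
Fix an integer $N>4C$ and let $M=\frac1N\sum_{j=1}^NT^j$. Then $\|M-TM\|\le2/N$, so
\begin{equation}\label{EqCesaro}
\|Mh\|_1\le\|SMh\|+\frac{4C}N\|h\|_1\quad\text{for all }h\in L_1.
\end{equation}

The operator $M$ is the convolution by $\nu=\frac1N\sum_{j=1}^N\mu^{*j}$. Each $\mu^{*j}$ is the product measure with means $(a_k^j)_k$, and $\sum_ka_k^{2j}=\infty$. By Kakutani's theorem \cite{Kak}, $\mu^{*j}$ is singular with respect to $m$, and hence so is $\nu$. Let $\nu_n$ be the density of $\nu$ with respect to $m$ on the algebra generated by the first $n$ coordinates. Then $\|\nu_n\|_1=1$ and $\nu_n\to0$ $m$-almost everywhere. Consequently $\lim_k\|\nu_k-\nu_n\|_1=2$ for every $n$.

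For $\omega\in\Omega$, let $h_n^\omega$ be $2^n$ times the indicator of the set of points which agree with $\omega$ in the first $n$ coordinates. Then $Mh_n^\omega$ is the translate of $\nu_n$ by $\omega$. Separable duals have the Radon--Nikod\'ym property \cite[Chapter III]{DU}. So there is a bounded Bochner measurable $G:\Omega\to Z^*$ with $SMh=\int hG\,dm$ for all $h\in L_1$. Thus $SMh_n^\omega=(\E_nG)(\omega)$, which converges in norm for almost every $\omega$.

Fix such an $\omega$ and apply \eqref{EqCesaro} to $h=h_k^\omega-h_n^\omega$. Letting $k\to\infty$ and then $n\to\infty$ gives $2\le8C/N$, contrary to the choice of $N$.
\end{proof}

The homeomorphism above cannot be replaced by a Lipschitz equivalence, since by Gateaux differentiation a separable space which Lipschitz embeds into $\ell_1$ embeds into it linearly. So the following classical question is not answered here.

\begin{problem}
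Is every Banach space Lipschitz equivalent to $\ell_1$ isomorphic to $\ell_1$?
\end{problem}

\section{A space uniformly homeomorphic to $c_0$}\label{SecC0}

The space $X_0$ is defined by a recursion in the style of Bourgain and F. Delbaen \cite{BD}, using long averages over successive blocks. We were guided by the asymptotic-$c_0$ $\mathcal L_\infty$-space of S. Argyros, I. Gasparis and P. Motakis \cite{AGM}, which showed that the necessary conditions of \cite{GKL2} do not force a space to be isomorphic to $c_0$. The homeomorphism comes from a nonlinear correction which the averages almost fail to detect (Lemma \ref{LemTheta}). The corrections are then glued along spheres, as in \cite{Ri,K2}.

\subsection{The space $X_0$}
We define finite sets $\Delta_1,\Delta_2,\dots$ by induction, together with integers $1\le l(\gamma)\le r(\gamma)$ for each of their elements. Call a nonempty set of previously defined elements \emph{admissible} if it can be listed as $\{\eta_1,\dots,\eta_n\}$ with
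\[r(\eta_i)<l(\eta_{i+1})\ \text{ for all }i<n\qquad\text{and}\qquad n=9^{l(\eta_1)}.\]
Let $\Delta_r$ consist of all pairs $\gamma=(r,C)$, where $C$ is an empty or admissible subset of $\bigcup_{k<r}\Delta_k$. Put $r(\gamma)=r$. Put $l(\gamma)=r$ if $C$ is empty, and $l(\gamma)=l(\eta_1)$ otherwise. We write $C=C(\gamma)$ and call its elements the \emph{children} of $\gamma$.

Thus $\gamma$ has either no children or $9^{l(\gamma)}\ge9$ children. The intervals $[l(\eta),r(\eta)]$ of its children are pairwise disjoint and contained in $[l(\gamma),r(\gamma)-1]$.

Let $\Gamma=\bigcup_r\Delta_r$. For $u\in\ell_\infty(\Gamma)$, let $Au(\gamma)$ be the mean of $u$ over $C(\gamma)$, with $Au(\gamma)=0$ if $C(\gamma)$ is empty. For $k\ge0$, put
\[|u|_k=\sup\{|u(\gamma)|:l(\gamma)>k\}.\]
These seminorms decrease with $k$, we have $|u|_0=\|u\|$, and $|Au|_k\le|u|_k$. Define
\[X_0=\Big\{x\in\ell_\infty(\Gamma):x-Ax\in c_0(\Gamma)\ \text{ and }\ \lim_k|x|_k=0\Big\}.\]
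This is a closed subspace of $\ell_\infty(\Gamma)$. Theorem \ref{ThmC0} follows from Propositions \ref{PropNotC0} and \ref{PropGlue} below.

\begin{proposition}\label{PropNotC0}
The space $X_0$ does not embed linearly into $c_0$.
\end{proposition}

\begin{proof}
For $\gamma\in\Gamma$, the equation $d_\gamma=\mathbf 1_{\{\gamma\}}+Ad_\gamma$ defines a function $d_\gamma$ on $\Gamma$, by induction on $r$. The same induction shows that $0\le d_\gamma\le1$, and that $d_\gamma(\eta)=0$ if $r(\eta)<r(\gamma)$ or $l(\eta)>l(\gamma)$. So $d_\gamma\in X_0$.

Fix an empty or admissible set $C$, and let $\gamma_r=(r,C)$ for all large $r$. A finite sum $x=\sum_r\pm d_{\gamma_r}$ vanishes on $C$. Hence $x=\pm1$ at the points $\gamma_r$ occurring in the sum, and $x=Ax$ at all other points. By induction, $\|x\|\le1$. It follows that $(d_{\gamma_r})_r$ is weakly null.

Let $J:X_0\to c_0$ be a bounded operator. The following claim shows that $J$ is not bounded below.

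\begin{claim}
For all $h,N\in\N$ and $\eps>0$, there are $\gamma\in\Gamma$ with $l(\gamma)>N$, and a finite sum $x$ of vectors $d_\eta$, such that
\[x(\gamma)\ge h,\qquad\|Jx\|\le\|J\|+\eps,\qquad\max_{k\le N}|Jx(k)|\le\eps.\]
\end{claim}

For $h=1$, take $x=d_\gamma$ with $\gamma=(r,\emptyset)$ and $r$ large. Assume the claim for $h$. Put $N_0=N$ and $\eps_i=2^{-i}\eps$. For $i=1,2,\dots$, let $\eta_i$ and $x_i$ be given by the claim for $(h,N_{i-1},\eps_i)$, and then choose $N_i\ge r(\eta_i)$ with $|Jx_i(k)|\le\eps_i$ for all $k>N_i$. Stop after $n=9^{l(\eta_1)}$ steps. The set $C=\{\eta_1,\dots,\eta_n\}$ is admissible. Let $\gamma=(r,C)$ and $x_{n+1}=d_\gamma$, where $r$ is so large that $|Jx_{n+1}(k)|\le\eps_{n+1}$ for all $k\le N_n$. Put $x=\sum_{i=1}^{n+1}x_i$.

At each coordinate $k$, the bound $|Jx_i(k)|\le\eps_i$ fails for at most one $i$, and for none if $k\le N$. This gives both estimates on $Jx$. Moreover, $l(\gamma)=l(\eta_1)>N$, and by positivity
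\[x(\gamma)\ge1+Ax(\gamma)\ge1+\frac1n\sum_{i=1}^nx_i(\eta_i)\ge h+1.\qedhere\]
\end{proof}

\subsection{A family of homogeneous bijections}
For $u\in\ell_\infty(\Gamma)$, define
\[\Theta u(\gamma)=\mathrm{sign}(u(\gamma))\,\big(|u(\gamma)|-|u|_{r(\gamma)}\big)_+.\]
In words, $\Theta$ keeps the part of $u(\gamma)$ which exceeds all values of $u$ located entirely after $\gamma$.

\begin{lemma}\label{LemTheta}
For all $u,v\in\ell_\infty(\Gamma)$ and $\gamma\in\Gamma$, the following hold.
\begin{enumerate}
\item $|\Theta u(\gamma)|\le|u(\gamma)|$ and $|u(\gamma)-\Theta u(\gamma)|\le|u|_{r(\gamma)}$.
\item $|\Theta u(\gamma)-\Theta v(\gamma)|\le|u(\gamma)-v(\gamma)|+|u-v|_{r(\gamma)}$.
\item $A(|\Theta u|)(\gamma)\le9^{-l(\gamma)}\|u\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is immediate. Item (2) holds because $(a,t)\mapsto\mathrm{sign}(a)(|a|-t)_+$ is $1$-Lipschitz in each variable on $\R\times[0,\infty)$. For (3), note that
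\[|\Theta u(\eta)|\le|u|_{l(\eta)-1}-|u|_{r(\eta)}\quad\text{for every }\eta\in\Gamma.\]
The children of $\gamma$ satisfy $r(\eta_i)\le l(\eta_{i+1})-1$. Summing over them and telescoping gives $\sum_i|\Theta u(\eta_i)|\le\|u\|$.
\end{proof}

For real $\rho\ge0$, let $\chi_\rho(\gamma)=\min\{1,(r(\gamma)-\rho)_+\}$, and define
\[F_\rho(x)=x-\chi_\rho\cdot\Theta(Ax),\qquad x\in X_0.\]

\begin{proposition}\label{PropF}
Each $F_\rho$ is a positively homogeneous bijection from $X_0$ onto $c_0(\Gamma)$. For all $x,x'\in X_0$ and $\rho,\rho'\ge0$, the following hold.
\begin{enumerate}
\item[(a)] $\|F_\rho(x)-F_{\rho'}(x')\|\le3\|x-x'\|+|\rho-\rho'|\,\|x'\|$.
\item[(b)] $\frac13\|x\|\le\|F_\rho(x)\|\le2\|x\|$.
\item[(c)] If $\|x\|,\|x'\|\le R$ and $\delta=\|F_\rho(x)-F_\rho(x')\|$, then
\[\|x-x'\|\le24\big(\delta+\sqrt{9^{-\rho}R\delta}\big).\]
\end{enumerate}
\end{proposition}

\begin{proof}
Homogeneity is clear. If $r(\gamma)\ge\rho+1$, Lemma \ref{LemTheta}(1) gives
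\[|F_\rho(x)(\gamma)|\le|(x-Ax)(\gamma)|+|x|_{r(\gamma)}.\]
Since each $\Delta_r$ is finite, $F_\rho(x)\in c_0(\Gamma)$. Item (a) and the upper bound in (b) follow from Lemma \ref{LemTheta}(1) and (2).

Put $y=F_\rho(x)$ and $u=Ax$. Then
\begin{equation}\label{EqU}
x=y+\chi_\rho\Theta u\quad\text{and}\quad u=Ay+A(\chi_\rho\Theta u).
\end{equation}
By Lemma \ref{LemTheta}(3), $\|u\|\le\|y\|+\|u\|/9$. Hence $\|x\|\le\|y\|+\|u\|\le3\|y\|$, which completes (b).

\smallskip
\emph{Proof of} (c). Let $u'=Ax'$ and $D_k=|u-u'|_k$. By \eqref{EqU} and Lemma \ref{LemTheta}(3),
\begin{equation}\label{EqFar}
D_k\le\delta+2R\,9^{-k-1}\quad\text{for all }k\ge0.
\end{equation}
Now let $\gamma\in\Gamma$ and $k\ge1$, and suppose that every child $\eta$ of $\gamma$ with $\chi_\rho(\eta)\ne0$ satisfies $r(\eta)\ge k$. At most one of these children has $l(\eta)\le k$, because their intervals are disjoint. By Lemma \ref{LemTheta}(2), $|\Theta u(\eta)-\Theta u'(\eta)|$ is at most $D_{l(\gamma)-1}+D_k$ for that child, and at most $2D_k$ for the others. So \eqref{EqU} gives
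\[|u(\gamma)-u'(\gamma)|\le\delta+2D_k+\tfrac19D_{l(\gamma)-1}.\]
Our assumption on the children holds whenever $l(\gamma)\ge k$. It also holds for every $\gamma$ when $k=q+1$, where $q=\lfloor\rho\rfloor$. Taking suprema in these two cases, we get
\[D_{k-1}\le\tfrac98(\delta+2D_k)\ \text{ for all }k\ge1\qquad\text{and}\qquad D_0\le\tfrac98(\delta+2D_{q+1}).\]
Therefore $D_{k-1}+\delta\le3(D_k+\delta)$ and $D_0+\delta\le3(D_{q+1}+\delta)$. It follows that $D_0+\delta\le3^j(D_{q+j}+\delta)$ for every $j\ge1$. Put $\lambda=9^{-\rho}R$. By \eqref{EqU}, Lemma \ref{LemTheta}(2) and \eqref{EqFar},
\[\|x-x'\|\le\delta+2D_0\le4\cdot3^j(\delta+9^{-j}\lambda)\quad\text{for all }j\ge1.\]
If $\delta=0$, let $j\to\infty$. Otherwise take the least $j\ge1$ with $9^{-j}\lambda\le\delta$, and note that $3^j\le3\max\{1,\sqrt{\lambda/\delta}\}$. This proves (c). In particular, $F_\rho$ is injective.

\smallskip
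\emph{Surjectivity.} By (a), (b), (c) and the completeness of $X_0$, the range of $F_\rho$ is closed. It is thus enough to reach every $y$ supported in a set $\{r\le N\}$. We solve
\begin{equation}\label{EqSolve}
x(\gamma)=y(\gamma)+\chi_\rho(\gamma)\,\Theta(Ax)(\gamma),\qquad\gamma\in\Gamma.
\end{equation}
Set $x=0$ on $\{l>N\}$; then \eqref{EqSolve} holds on that set. Suppose that $x$ has been defined on $\{l>k\}$, for some $1\le k\le N$, and is bounded there by $B$. If $l(\gamma)=k$, the right hand side of \eqref{EqSolve} involves only the values of $x$ on $\{l>k\}$ and at the first child $\eta_1$ of $\gamma$, if there is one. As $r(\eta_1)<r(\gamma)$, equation \eqref{EqSolve} defines $x$ on $\{l=k\}$ by induction on $r(\gamma)$. Moreover,
\[|x(\gamma)|\le\|y\|+B+\tfrac19|x(\eta_1)|,\]
with the last term absent if $\gamma$ has no children. So $x$ is bounded on $\{l=k\}$ by $\frac98(\|y\|+B)$.

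After $N$ such steps we have a solution $x\in\ell_\infty(\Gamma)$ with $|x|_N=0$. If $r(\gamma)\ge\max\{N,\rho\}+1$, then $|Ax|_{r(\gamma)}=0$ and \eqref{EqSolve} reads $x(\gamma)=Ax(\gamma)$. Hence $x\in X_0$ and $F_\rho(x)=y$.
\end{proof}

\subsection{Gluing}
Estimate (c) is uniform on the ball of radius about $9^\rho$. So we let $\rho$ grow logarithmically with the norm.

\begin{proposition}\label{PropGlue}
There is a bijection $\Phi:X_0\to c_0(\Gamma)$ which is $25$-Lipschitz and satisfies
\[\|\Phi^{-1}(y)-\Phi^{-1}(y')\|\le385\big(\|y-y'\|+\|y-y'\|^{1/2}\big)\quad\text{for all }y,y'\in c_0(\Gamma).\]
\end{proposition}

\begin{proof}
Let $\rho(t)=\log_9(1+t)$. Put $\Phi(0)=0$ and, for $\|x\|=t>0$,
\[\Phi(x)=t\,\frac{F_{\rho(t)}(x)}{\|F_{\rho(t)}(x)\|}.\]
Since $F_{\rho(t)}$ is a positively homogeneous bijection, $\Phi$ maps the sphere of radius $t$ of $X_0$ bijectively onto that of $c_0(\Gamma)$. Its inverse is given by the same formula with $F_{\rho(t)}^{-1}$ in place of $F_{\rho(t)}$.

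As $\Phi$ preserves norms, we only need to estimate it and its inverse on pairs of nonzero points. Let their norms be $t\ge t'>0$, let $d\ge t-t'$ be their distance, and write $\rho=\rho(t)$ and $\rho'=\rho(t')$. We use the elementary inequalities
\begin{equation}\label{EqElem}
t'(\rho-\rho')\le d\quad\text{and}\quad\Big\|t\frac a{\|a\|}-t'\frac b{\|b\|}\Big\|\le d+\frac{2t}{\|a\|}\|a-b\|,
\end{equation}
the second being valid for all nonzero vectors $a$ and $b$.

Suppose first that the points are $x,x'\in X_0$, and let $a=F_\rho(x)$ and $b=F_{\rho'}(x')$. Proposition \ref{PropF} gives $\|a\|\ge t/3$ and $\|a-b\|\le4d$. By \eqref{EqElem}, $\|\Phi(x)-\Phi(x')\|\le25d$.

Suppose now that they are $y,y'\in c_0(\Gamma)$, and let $a=F_\rho^{-1}(y)$ and $b=F_{\rho'}^{-1}(y')$. By (b), $t/2\le\|a\|\le3t$ and $\|b\|\le3t'$. By (a),
\[\|F_\rho(a)-F_\rho(b)\|\le d+\|F_{\rho'}(b)-F_\rho(b)\|\le d+3t'(\rho-\rho')\le4d.\]
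We apply (c) with $R=3t$. Since $9^{-\rho}R\le3$, it gives $\|a-b\|\le96(d+\sqrt d)$. By \eqref{EqElem}, $\|\Phi^{-1}(y)-\Phi^{-1}(y')\|\le d+4\|a-b\|\le385(d+\sqrt d)$.
\end{proof}

Since $\Gamma$ is countably infinite, this completes the proof of Theorem \ref{ThmC0}.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Uniform homeomorphisms between Banach spaces are coarse Lipschitz equivalences, so (1) implies (2). Since $\ell_1$ is a separable dual, Theorems \ref{ThmL1} and \ref{ThmC0} show that (2) fails for $\ell_1$ and for $c_0$. So (2) implies (3). Finally, (3) implies (1) by Theorem \ref{ThmSums} if $p\ne2$, and by \cite[Corollary 3.6]{BrL} if $p=2$.
\end{proof}

\end{document}
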